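\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,lmodern}

\newcommand{\Barany}{B\'ar\'any}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Lattice polytopes, affine surface area, generic limit shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a convex body $K$ in $\RR^d$, let $\PP(K,n)$ be the family of convex polytopes in $K$ with vertices in $\frac1n\ZZ^d$. We prove that in every dimension these polytopes have a limit shape, for all $K$ in an open and dense set of convex bodies. The main step is to show that every body in this set contains exactly one convex body of maximal affine surface area. That body is the limit shape.
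\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this paper is the typical shape of a convex lattice polytope that lies in a given convex body. A convex body is a compact convex set with non-empty interior. The convex bodies in $\RR^d$ form a space $\mathcal K^d$, metrized by the Hausdorff distance $\dist$. For $K\in\mathcal K^d$, let $\PP(K,n)$ be the finite family of convex polytopes $P\subset K$ with vertices in $\frac1n\ZZ^d$. Our main result says that, unless $K$ belongs to a nowhere dense set, almost all of these polytopes look alike when $n$ is large.

\begin{theorem}\label{th:shape}
For every $d\ge3$ there is an open and dense set $\mathcal U\subset\mathcal K^d$ with the following property. Each $K\in\mathcal U$ contains a convex body $K_0$ such that, for every $\eps>0$,
\[
\lim_{n\to\infty}\frac{\card\{P\in\PP(K,n)\mid \dist(P,K_0)>\eps\}}{\card\PP(K,n)}=0 .
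\]
\end{theorem}

In particular, arbitrarily close to any convex body there are rational polytopes, and smooth bodies, that have a limit shape and still have one after every small perturbation.

In the plane the limit shape was found by \Barany~\cite{B95}, Sinai~\cite{Si} and Vershik~\cite{V} for the square, and by \Barany~\cite{B97} for all $K$; see also \cite{VZ}. In higher dimensions \Barany{} and Vershik~\cite{BV} determined the order of magnitude of $\log\card\PP(K,n)$. \Barany, Bureaux and Lund~\cite{BBL} obtained limit shapes for lattice zonotopes, and asked in their Question~1 whether $\PP(K,n)$ has a limit shape when $d>2$. Theorem~\ref{th:shape} gives a positive answer in all dimensions for an open and dense set of bodies. It does not decide the question for every individual body.

The body $K_0$ solves a variational problem. Write $\Omega$ for the affine surface area and $A(K)$ for its maximum over the convex bodies $L\subset K$. A body attaining this maximum is a \emph{maximizer in $K$}. Most of our work goes into the following statement.

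\begin{theorem}\label{th:unique}
For every $d\ge3$, the convex bodies that contain exactly one maximizer form a set whose interior is dense in $\mathcal K^d$.
\end{theorem}

Uniqueness was proved in \cite{B97} for planar bodies, and by Schneider~\cite{Sch14} for bodies of elliptic type, which are their own maximizers. \Barany~\cite{B02} names the uniqueness problem as one of the obstacles in higher dimensions. The regularity of maximizers in $\RR^3$ was studied by Sheng, Trudinger and Wang~\cite{STW}. The difficulty is that $\Omega$ is concave on graphs over a fixed domain, but this concavity does not pass to closed surfaces, and the Euler equation is of fourth order.

Theorem~\ref{th:shape} follows at once from Theorem~\ref{th:unique} and the next result, which holds for all bodies.

\begin{theorem}\label{th:count}
For every $d\ge 3$ there is a constant $c_d>0$ such that, for all $K\in\mathcal K^d$,
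\[
n^{-\frac{d(d-1)}{d+1}}\log\card\PP(K,n)\longrightarrow c_d\,A(K).
\]
For every $\eps>0$, the proportion of $P\in\PP(K,n)$ that are at distance more than $\eps$ from every maximizer in $K$ tends to $0$.
\end{theorem}

Section~\ref{sec:body} collects the facts on affine surface area that we use, and Section~\ref{sec:count} contains the proof of Theorem~\ref{th:count}. In Section~\ref{sec:pen} we replace the constraint $L\subset K$ by a penalty and show that the optimal bodies are then smooth. Theorem~\ref{th:unique} is proved in Section~\ref{sec:unique}, by concentrating the penalty on many small caps. Section~\ref{sec:questions} states what remains open. Two analytic tools are established in the appendix.

\section{The limiting body}\label{sec:body}

Throughout, $d\ge3$ and
\[
m=d-1,\qquad \theta=\frac1{d+1},\qquad \kappa=m\theta<1,\qquad \lambda=d\kappa .
\]
Points of $\RR^d$ are written $(x,t)$ with $x\in\RR^m$, and the $t$-axis is vertical. If $B$ is a ball or a parallelepiped, $sB$ is its dilate about its centre. The letters $c,C$ denote positive constants that may change from line to line.

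A convex function $u$ has a second order Taylor expansion almost everywhere, and $\det D^2u$ is the density of the absolutely continuous part of its Monge--Amp\`ere measure $\mu_u$. Put
\[
J(u,E)=\int_E(\det D^2u)^\theta\,dx .
\]
A fine simplicial fan with apex inside a convex body $L$ cuts $\partial L$ into finitely many \emph{pieces}, which overlap in null sets. In suitable orthonormal coordinates each piece is the graph of the lower boundary function $u$ of $L$ over a compact set $E$ in the interior of the projection of $L$. The affine surface area $\Omega(L)$ is the sum of the numbers $J(u,E)$. It is set to $0$ when $L$ has no interior.

The following facts can be found in \cite{Hug,Lut} and \cite[Section 10.5]{Sch}. An affine map $\Phi$ multiplies $\Omega$ by $|\det\Phi|^\kappa$. The functional $\Omega$ is upper semicontinuous, and $\Omega(L)\le C(\vol L)^\kappa$. Let $h_L$ be the support function, $S_L$ the surface area measure and $\sigma$ the Lebesgue measure on the unit sphere $\Sph^m$. Then
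\begin{equation}\label{eq:sphere}
\Omega(L)=\int_{\Sph^m}f_L^{1-\theta}\,d\sigma,\qquad f_L=\det(\nabla^2h_L+h_LI),
\end{equation}
and $f_L$ is the density of the absolutely continuous part of $S_L$.

So maximizers exist. If $K_j\to K$ in $\mathcal K^d$, then $A(K_j)\to A(K)$ by monotonicity and homogeneity. Hence every limit of maximizers in $K_j$ is a maximizer in $K$.

The function $\det^\theta$ is concave on positive semidefinite matrices. More precisely, if $a_i=(\det M_i)^\theta\le C$ for $i=0,1$, then Minkowski's determinant inequality gives
\begin{equation}\label{eq:concave}
\Bigl(\det\frac{M_0+M_1}2\Bigr)^\theta\ge\Bigl(\frac{a_0^{1/\kappa}+a_1^{1/\kappa}}2\Bigr)^{\kappa}\ge\frac{a_0+a_1}2+c\,(a_1-a_0)^2 .
\end{equation}

\section{The number of lattice polytopes}\label{sec:count}

We identify a polytope with its vertex set, so we count sets in convex position. By \cite{BV}, the full-dimensional lattice polytopes of volume at most $V$ fall into at most $\exp(CV^\kappa)$ classes under lattice-preserving affine maps. Each class has polynomially many members in $nK$, and a lower-dimensional polytope becomes full-dimensional after at most $d$ vertices are added. Thus, with $C$ depending only on $d$,
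\begin{equation}\label{eq:BV}
\limsup_{n\to\infty} n^{-\lambda}\log\card\PP(K,n)\le C(\vol K)^\kappa .
\end{equation}

\subsection{Counting near a paraboloid}

Let $q(x)=|x|^2$ and $Q=(0,1)^m$. A \emph{flag} is a point $(x,t)$ together with an affine function $\ell$ on $\RR^m$ with $\ell(x)=t$. It is \emph{admissible} if $t>q(x)$ and the ball $\{\ell\ge q\}$ lies in $Q$. The admissible flags form a bounded open set. A finite set $X\subset\RR^d$ is \emph{admissible} if each of its points belongs to an admissible flag such that the other points of $X$ are strictly above the graph of $\ell$.

Let $N(\Gamma)\ge1$ be the number of admissible subsets of $\Gamma$. Let $\mathcal X$ be the space of lattices of determinant one in $\RR^d$, with its invariant probability measure. For $\Lambda\in\mathcal X$ and $s>0$ define
\[
F(s,\Lambda)=s^{-\lambda}\min_{b\in\RR^d}\log N(s^{-1}\Lambda+b),\qquad
c^*=\inf_{\Lambda\in\mathcal X}\ \liminf_{s\to\infty}F(s,\Lambda).
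\]
Admissibility is an open condition, so $F$ is lower semicontinuous in $\Lambda$. By \eqref{eq:BV}, $c^*$ is finite.

\begin{lemma}\label{l:average}
For every $s_0>0$ we have $\int_{\mathcal X}F(s_0,\Lambda)\,d\Lambda\le c^*$.
\end{lemma}

\begin{proof}
For large $s$ define $r$ by $s^dr^{d+1}=s_0^d$, so that $s^\lambda r^m=s_0^\lambda$. The maps
\[
\Phi_a(x,t)=(a+rx,\ q(a)+2r\,a\cdot x+r^2t),\qquad a\in\RR^m,
\]
preserve the graph of $q$. If the cubes $a_i+\{rx\mid x\in Q\}$ are disjoint subsets of $Q$ and the sets $X_i$ are admissible, then $\bigcup\Phi_{a_i}(X_i)$ is admissible. Indeed, all points are above the paraboloid, and each hyperplane is below it outside its own cube.

The set $\Phi_a^{-1}(s^{-1}\Lambda+b)$ is a translate of $s_0^{-1}D_rU_a\Lambda$, where
\[
U_a(x,t)=(x,t-2a\cdot x),\qquad D_r=\diag(r^{1/d},\dots,r^{1/d},r^{-m/d}).
\]
Let the $a_i$ run through a translate of $r\ZZ^m$, and average over the translate. This gives
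\[
F(s,\Lambda)\ge\int_{(0,1-r)^m}F(s_0,D_rU_a\Lambda)\,da .
\]
Since $D_rU_aD_r^{-1}=U_{a/r}$, the $U_a$ form the expanding horospherical subgroup of $D_r$. So, for every $\Lambda$ and for $a$ uniform in a cube, $D_rU_a\Lambda$ becomes equidistributed in $\mathcal X$ as $r\to0$; see \cite[Theorem 1.1]{KM}. As $F(s_0,\cdot)$ is non-negative and lower semicontinuous, the lemma follows.
\end{proof}

\begin{lemma}\label{l:robust}
Let $\mathcal F$ be a compact set of admissible flags, and let $N_{\mathcal F}(\Gamma)$ count the subsets of $\Gamma$ that are admissible by means of flags in $\mathcal F$. For every $\Lambda\in\mathcal X$,
\[
c':=\limsup_{s\to\infty}\ s^{-\lambda}\max_b\log N_{\mathcal F}(s^{-1}\Lambda+b)\le c^*.
\]
\end{lemma}

\begin{proof}
All affine maps close enough to the identity send $\mathcal F$ to admissible flags. A translate of $s^{-1}g\Lambda$ is obtained from $s^{-1}\Lambda+b$ by applying $g$ and then a translation of size $O(1/s)$. So $\Lambda$ has a neighbourhood, of measure $\beta>0$, on which
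\[
F(s,\cdot)\ge s^{-\lambda}\max_b\log N_{\mathcal F}(s^{-1}\Lambda+b)
\]
for large $s$. Along a sequence realizing $c'$, Lemma~\ref{l:average} and Fatou's lemma give $c^*\ge\beta c'+(1-\beta)c^*$.
\end{proof}

We set $c_d=2^{-\kappa}c^*$; note that $J(q,Q)=2^\kappa$.

\subsection{Counting near a convex body}

Consider a piece of $\partial L$, the graph of $u$ over $E$, and fix a small $\eps>0$. Almost every $x_0\in E$ is a Lebesgue point of $(\det D^2u)^\theta$ at which $u$ has a second order expansion. Suppose also that $\det D^2u(x_0)>0$. Take an affine map $\Phi$ that preserves the upward direction, sends the graph of $q$ to the Taylor paraboloid at $x_0$, and sends $Q$ horizontally to a parallelepiped $R$ centred at $x_0$. We call $R$ a \emph{cell}. Cells of a fixed shape and arbitrarily small size exist at $x_0$.

If $R$ is small, then in the coordinates given by $\Phi$ we have $|u-q|\le\eps$ on $3Q$. In these coordinates $\frac1n\ZZ^d$ is a translate of $s^{-1}\Lambda$, where $\Lambda\in\mathcal X$ does not depend on $n$ and $s^\lambda=|\det\Phi|^\kappa n^\lambda$. By the Lebesgue property,
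\begin{equation}\label{eq:cell}
c^*s^\lambda=(1+O(\sqrt\eps))\,c_d\,J(u,R')\,n^\lambda
\end{equation}
for $R'=R$, and also for the dilates $R'=(1+O(\sqrt\eps))R$ used below.

\begin{proposition}\label{p:lower}
For every convex body $L$,
\[
\liminf_{n\to\infty} n^{-\lambda}\log\card\PP(L,n)\ge c_d\,\Omega(L).
\]
\end{proposition}

\begin{proof}
By Vitali's theorem there are finitely many small cells $R$ whose dilates $R'=(1+5\sqrt\eps)R$ are disjoint, lie in the interiors of the sets $E$, and carry all but $\eps$ of $\Omega(L)$. In each cell choose a set of lattice points which, in the coordinates of the cell, is an admissible set raised by $\eps$. These points are above the graph of $u$, so they lie in $L$.

If $\ell$ belongs to an admissible flag, then $q-\ell\ge4\eps$ at distance at least $2\sqrt\eps$ from $Q$. Hence $\ell+\eps<u$ on $\partial R'$, and by convexity the cap cut off from $L$ by the graph of $\ell+\eps$ meets $\partial L$ only over $R'$. Two caps of $L$ that are disjoint on $\partial L$ are disjoint. So the union of the chosen sets is in convex position. The definition of $c^*$ and \eqref{eq:cell} give the result as $\eps\to0$.
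\end{proof}

\begin{proposition}\label{p:upper}
For every compact convex set $L$ and every $\eta>0$ there is $\delta>0$ such that, for large $n$, at most $\exp\{(c_d\Omega(L)+\eta)n^\lambda\}$ polytopes $P$ with vertices in $\frac1n\ZZ^d$ satisfy $\dist(P,L)<\delta$.
\end{proposition}

\begin{proof}
If $L$ has no interior, use \eqref{eq:BV}. Otherwise we treat each piece separately. We cover $E$ by finitely many open sets, choose $\delta$ last, and count the possible sets of lower vertices of $P$ over each open set. The \emph{cost} of an open set is the upper limit of $n^{-\lambda}$ times the logarithm of this count. There are three kinds of sets.

First, let $R$ be a cell and $R'=(1-10\sqrt\eps)R$. In the coordinates of the cell, the lower boundary of $P$ is within $2\eps$ of $q$ on $3Q$. Let $(x,t)$ be a lower vertex over $R'$, and let the graph of $\ell$ support $P$ at this vertex only. The function $\ell+3\eps-q$ is at least $\eps$ at $x$ and at most $5\eps$ on $3Q$. So it is non-negative exactly on a ball of radius at most $\sqrt{5\eps}$ that contains $x$. Thus the vertices over $R'$, raised by $3\eps$, form an admissible set, with flags in a fixed compact set. By Lemma~\ref{l:robust} and \eqref{eq:cell}, the cost of $R'$ is at most $(1+O(\sqrt\eps))c_dJ(u,R')$.

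Second, let $u$ have a second order expansion at $x_0$ with $\det D^2u(x_0)=0$. After a volume-preserving linear change of $x$ we have $D^2u(x_0)\le\eps I$. Over a small cube $R'$ of side $r$ centred at $x_0$, the graph lies in a parallelepiped of volume at most $C\eps r^{m+2}$. By \eqref{eq:BV} the cost is at most $C\eps^\kappa|R'|$.

By Vitali's theorem, finitely many disjoint sets $R'$ of these two kinds, lying in an arbitrarily small neighbourhood of $E$, cover $E$ except for a compact set of measure less than $\eps$. For small $r$, cover this remainder by $k\le C\eps r^{-m}$ cubes of side $r$ with bounded overlap. These are the sets of the third kind. On such a cube $R'$, the convex function $u$ is within $Cr^{2-m}\Delta u(CR')$ of an affine function, where $\Delta u$ is the Laplacian measure. So the graph over these cubes lies in $k$ parallelepipeds of total volume at most $Cr^2$. By \eqref{eq:BV} and H\"older's inequality their total cost is at most $Ck^{1-\kappa}r^{2\kappa}\le C\eps^{1-\kappa}$.

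Adding the costs and taking $\eps$ small completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:count}]
The compact convex subsets of $K$ form a compact space. Proposition~\ref{p:upper} and a finite cover give the upper bound $c_dA(K)$. Proposition~\ref{p:lower}, applied to a maximizer, gives the same lower bound. The convex hull of the integer points in a ball of radius $n$ has at least $cn^\lambda$ vertices \cite{BL}, and all subsets of these are in convex position. Hence $c_d>0$.

Finally, the sets at distance at least $\eps$ from all maximizers form a compact family. On it the supremum of $\Omega$ is attained, so it is less than $A(K)$. Proposition~\ref{p:upper} shows that the polytopes in this family are an exponentially small proportion of $\PP(K,n)$.
\end{proof}

\section{A penalized problem}\label{sec:pen}

\subsection{Two tools}

For a function $u$ with $D^2u>0$, put
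\[
\LL[u]=\theta\,U^{ij}Y_{ij},\qquad (U^{ij})=\cof D^2u,\qquad Y=(\det D^2u)^{\theta-1}.
\]
Since $U^{ij}$ is divergence free, $\LL[u]$ is the first variation of $J$.

Let $u$ be convex near a closed ball $\overline B\subset\RR^m$. A \emph{competitor} is a convex function $v$ that equals $u$ outside a compact subset of $B$. We say that $u$ is
\begin{itemize}
\item \emph{maximal from inside} if $J(v,B)\le J(u,B)$ for all competitors $v\ge u$;
\item \emph{maximal with force} $g\in L^\infty(B)$ if $J(v,B)-J(u,B)\le\int g\,(v-u)$ for all competitors $v$.
\end{itemize}
Competitors have the same Lipschitz bound as $u$. So if $u$ describes part of the boundary of a convex body and $B$ is small, every competitor describes a nearby convex body. The next two statements are proved in the appendix.

\begin{proposition}\label{p:local}
Let $u_j\to u$ uniformly near $\overline B$, all functions being convex, and let $x_0\in B$.
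\begin{enumerate}
\item[(i)] Suppose that the $u_j$ are maximal from inside, and that $u(x_0)<\ell(x_0)$ and $u>\ell$ on $\partial B$ for some affine $\ell$. Then $\mu_{u_j}\le C\,dx$ in a fixed neighbourhood of $x_0$, for large $j$.
\item[(ii)] Suppose that $u$ is strictly convex and $C^1$, and that the $u_j$ are maximal with uniformly bounded forces $g_j$. Then in a fixed neighbourhood of $x_0$, for large $j$, the $u_j$ are bounded in $W^{4,p}$ for every finite $p$, $D^2u_j\ge cI$, and $\LL[u_j]=g_j$. In particular $u_j\to u$ in $C^3$ there.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{l:uc}
Let $P_1,P_2$ be second order elliptic operators on $\Sph^m$ with smooth real coefficients. Let $y,z$ be smooth functions with
\[
|P_1y|\le C(|y|+|\nabla y|+|z|),\qquad
|P_2z|\le C(|y|+|\nabla y|+|\nabla^2y|+|z|+|\nabla z|).
\]
If $y$ and $z$ vanish on a non-empty open set, they vanish identically.
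\end{lemma}

\subsection{Smoothness of the optimal bodies}

Fix a convex body $K_*$ with smooth support function $h_*$. Let $\pi$ be the smooth convex function that vanishes on $(-\infty,0]$ and has $\pi''(t)=e^{t-1/t}$ for $t>0$. A \emph{weight} is a smooth function $b\ge0$ on $\Sph^m$ whose support lies in no closed hemisphere. For a compact convex set $L$ define
\[
E_b(L)=\Omega(L)-\int_{\Sph^m}b\,\pi(h_L-h_*)\,d\sigma .
\]
The integral is the \emph{penalty}. We call $L$ \emph{$b$-optimal} if it maximizes $E_b$.

The penalty grows exponentially with $\max_L|z|$, while $\Omega$ grows polynomially. So $b$-optimal sets exist and lie in a fixed ball. They are bodies, because $E_b(K_*)>0$.

\begin{lemma}\label{l:curv}
If $L$ is $b$-optimal and lies in the ball $B_R$ of radius $R$ about the origin, then $S_L\le M\sigma$, where $M$ depends only on $d$, $K_*$, $R$ and $\sup b$.
\end{lemma}

\begin{proof}
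Let $M\ge R^m$. The bodies $L'$ with $L\subset L'\subset B_R$ and $S_{L'}\le M\sigma$ form a non-empty compact family. Take one of least mean width. Write $h,h'$ for the two support functions, and put $D=\{h'>h\}$.

We claim that $S_{L'}=M\sigma$ on $D$. In a small spherical cap inside $D$, solve the Monge--Amp\`ere equation $\det(\nabla^2\tilde h+\tilde hI)=M$ in the sense of Aleksandrov, with boundary values $h'$. Then $\tilde h\le h'$ by comparison, and $\tilde h>h$ if the cap is small. Put $\tilde h=h'$ outside the cap, and let
\[
L''=\{z\mid z\cdot\xi\le\tilde h(\xi)\text{ for all }\xi\in\Sph^m\}.
\]
Then $L\subset L''\subset L'$. The measure $S_{L''}$ is carried by the set $\{h_{L''}=\tilde h\}$. On this set the subdifferential of $h_{L''}$ is contained in that of $\tilde h$ inside the open cap, and in that of $h'$ elsewhere. So $S_{L''}\le M\sigma$. By minimality $L''=L'$, hence $\tilde h=h'$, and the claim follows.

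Off $D$ we have $f_{L'}=f_L$ almost everywhere. Let $S(\cdot)$ denote the total surface area. By \eqref{eq:sphere} and the concavity of $t^{1-\theta}$,
\[
\Omega(L')-\Omega(L)\ge(1-\theta)M^{-\theta}\int_D(M-f_L)\,d\sigma\ge(1-\theta)M^{-\theta}\bigl(S(L')-S(L)\bigr).
\]
Let $S_{m-1}(L',\cdot)$ be the area measure of order $m-1$. The monotonicity of mixed volumes gives the first inequality in
\[
S(L')-S(L)\ge\int(h'-h)\,dS_{m-1}(L',\cdot)\ge M^{1-1/m}\int(h'-h)\,d\sigma .
\]
The second is Maclaurin's inequality for the principal radii of $L'$, whose product is $M$ on $D$.

On the other hand, passing from $L$ to $L'$ raises the penalty by at most $C\int(h'-h)\,d\sigma$, with $C$ independent of $M$. Since $1-\theta-1/m>0$, optimality forces $L'=L$ when $M$ is large.
\end{proof}

\begin{proposition}\label{p:smooth}
Let $b$ be a weight.
\begin{enumerate}
\item[(i)] Every $b$-optimal body is smooth and has positive curvature. With $\mathcal A=\nabla^2h+hI$, its support function $h$ and $w=(\det\mathcal A)^{-\theta}$ satisfy
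\begin{equation}\label{eq:EL}
\det\mathcal A=w^{-1/\theta},\qquad (1-\theta)\cof\mathcal A:(\nabla^2w+wI)=b\,\pi'(h-h_*).
\end{equation}
The function $b\,\pi'(h-h_*)$ is not identically zero.
\item[(ii)] Two $b$-optimal bodies whose support functions agree on a non-empty open set coincide.
\item[(iii)] Let $b_j$ be uniformly bounded weights with $b_j\sigma\to b\sigma$ weakly, and let $L_j$ be $b_j$-optimal. Then a subsequence converges in $C^3$ to a $b$-optimal body.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L$ be $b$-optimal, and let $u$ describe $\partial L$ locally. Lemma~\ref{l:curv} gives $\mu_u\ge dx/M$. The penalty is monotone under inclusion, so $u$ is maximal from inside. An extreme point of $L$ lies in open caps of arbitrarily small diameter. Near such a point Proposition~\ref{p:local}(i), applied to a constant sequence, therefore gives $\mu_u\le C\,dx$.

Under these two bounds, Caffarelli's localization theorem \cite{Ca1} says that a face of the graph with more than one point has no extreme point in the open set where the bounds hold. Every face of $L$ has an extreme point, so $L$ is strictly convex. Now all boundary points are extreme and the two bounds hold everywhere. By \cite{Ca3}, $\partial L$ is $C^1$.

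Let $v$ be a competitor. In the direction $(p,-1)$, the support function of the body described by $u+t(v-u)$ is the Legendre transform of that function at $p$. Its derivative at $t=0$ is $-(v-u)(x)$, where $Du(x)=p$. So the derivative of the penalty is $\int g\,(v-u)\,dx$, with
\begin{equation}\label{eq:force}
g=-b\,\pi'(h-h_*)\,(1+|Du|^2)^{-(m+2)/2}\det D^2u ,
\end{equation}
where $b$, $h$ and $h_*$ are evaluated at the outer normal. This function is bounded. By optimality and the concavity of $J$, the function $u$ is maximal with force $g$. Proposition~\ref{p:local}(ii) gives $u\in W^{4,p}$, $D^2u>0$ and $\LL[u]=g$, and the Schauder estimates then show that $u$ is smooth.

System \eqref{eq:EL} is the Euler equation of $E_b$, computed from \eqref{eq:sphere}. If $b\,\pi'(h-h_*)$ vanished identically, a small dilation would increase $E_b$. This proves (i).

For (ii), subtract the two systems \eqref{eq:EL}. The differences of the functions $h$ and of the functions $w$ satisfy the hypotheses of Lemma~\ref{l:uc}.

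In (iii) the $L_j$ lie in a fixed ball, and the penalties converge uniformly on bounded families of convex sets. So a subsequence converges in the Hausdorff metric to a $b$-optimal body, which is smooth and strictly convex by (i). Proposition~\ref{p:local}(i) bounds the forces \eqref{eq:force} uniformly, and Proposition~\ref{p:local}(ii) gives convergence in $C^3$.
\end{proof}

\section{Uniqueness of the maximizer}\label{sec:unique}

Bodies with smooth support function are dense in $\mathcal K^d$. So Theorem~\ref{th:unique} follows if we find, arbitrarily close to $K_*$, an open set of bodies with a single maximizer.

A maximizer in an arbitrary container need not be smooth where it touches the container. We shall arrange that contact occurs only over many small balls. There we use nothing but the concavity of $J$. Elsewhere the surfaces are smooth and we use the second variation. As in the homogenization of perforated domains \cite{CM}, the balls have small total volume and yet they hold the surface in place.

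\subsection{Construction of the containers}

Fix a small $\delta>0$, and a weight $a$ that is positive exactly on $\{|\xi_d|>\delta\}$. The optimal bodies for the weights $ta$, $t\ge1$, lie in a fixed ball and have bounded penalty. So, after replacing $a$ by a large multiple, every $a$-optimal body satisfies
\begin{equation}\label{eq:close}
h\le h_*+\delta\quad\text{on }\{|\xi_d|\ge\delta\}.
\end{equation}

Let $k$ be a large integer and $\eps>0$. Take a maximal $\eps$-separated set $\{\xi_j\}\subset\Sph^m$. Choose a smooth function $\chi$ with $0\le\chi\le Ck^m$, supported in the caps of radius $\eps/k$ about the $\xi_j$, whose integral over the $j$th cap is the measure of the Voronoi cell of $\xi_j$. For fixed $k$ we have $\chi\sigma\to\sigma$ weakly as $\eps\to0$.

By Proposition~\ref{p:smooth}(iii) we can choose $\eps=\eps_k\le k^{-m}$ so small that, for $b_k=a\chi$, some $b_k$-optimal body $L_k$ is within $1/k$ of an $a$-optimal body in $C^3$. By the same proposition the $a$-optimal bodies form a compact set in $C^3$. Passing to a subsequence, we may assume that
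\[
L_k\to L\ \text{ in }C^3,\qquad L\text{ is $a$-optimal.}
\]
Let $Z_k$ be the support of $b_k$, and define
\[
K_k=\{z\in\RR^d\mid z\cdot\xi\le\max(h_{L_k}(\xi),h_*(\xi))\text{ for all }\xi\in Z_k\}.
\]
This set contains $L_k$ and $K_*$. For large $k$ the set $Z_k$ is $2\delta$-dense in the sphere, so \eqref{eq:close} gives $\dist(K_k,K_*)\le C\delta$, with $C$ depending only on $K_*$. Hence Theorem~\ref{th:unique} is a consequence of the following statement.

\begin{proposition}\label{p:main}
For large $k$, every convex body in some neighbourhood of $K_k$ contains exactly one maximizer.
\end{proposition}

We begin with the body $K_k$ itself.

\begin{lemma}\label{l:Kk}
The only maximizer in $K_k$ is $L_k$.
\end{lemma}

\begin{proof}
Let $L'$ be a maximizer. Then $\Omega(L')\ge\Omega(L_k)$, and $b_k\pi(h_{L'}-h_*)\le b_k\pi(h_{L_k}-h_*)$ at every point. So $L'$ is $b_k$-optimal and these two functions are equal. Thus $h_{L'}=h_{L_k}$ on the non-empty open set where $b_k\pi'(h_{L_k}-h_*)>0$. Now apply Proposition~\ref{p:smooth}(ii).
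\end{proof}

\subsection{The second variation}

Let $\Gamma^\pm$ be the part of $\partial L$ where the outer normal satisfies $\pm\xi_d\ge\delta/2$. Choose a smooth vector field $e$ on $\partial L$ that points transversally into $L$ and is a vertical unit vector on $\Gamma^\pm$. The boundary of any convex body close to $L$ has the form $\{z+\psi(z)e(z)\mid z\in\partial L\}$.

We identify $\Gamma^-$ with its projection to $\RR^m$, over which it is the graph of a convex function $u$. There the nearby surface is the graph of $u+\psi$. The same description applies to $\Gamma^+$ after a reflection. All formulas written in terms of $x\in\RR^m$ refer to both parts.

Where $\psi$ is small in $C^2$, the affine surface area is the integral of a smooth function $\Psi(z,\psi,\nabla\psi,\nabla^2\psi)$. This function is $\det^\theta$ of a positive definite matrix, which depends on $\nabla^2\psi$ by adding a non-zero scalar multiple of it. Let $\beta(v)$ be minus the second derivative of $\Psi(z,tv,t\nabla v,t\nabla^2v)$ at $t=0$. Put $\BB_G(v)=\int_G\beta(v)$ and $\BB=\BB_{\partial L}$. Since $m\theta<1$,
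\begin{equation}\label{eq:garding}
\beta(v)\ge c|\nabla^2v|^2-C(v^2+|\nabla v|^2).
\end{equation}
On $\Gamma^\pm$ we have $\beta(v)\ge0$, because there $\Psi$ is $(\det D^2(u+\psi))^\theta$.

Put $H=-\LL[u]$ on $\Gamma^\pm$ and $H=0$ elsewhere. By \eqref{eq:force} and Proposition~\ref{p:smooth}(i), $H\ge0$, and $\{H>0\}$ is the non-empty open set corresponding to the normals at which $a\,\pi'(h_L-h_*)>0$.

\begin{lemma}\label{l:stable}
If $v\in W^{2,2}(\partial L)$ vanishes on $\{H>0\}$ and $\BB(v)\le0$, then $v=0$.
\end{lemma}

\begin{proof}
For smooth $v$, let $\dot h$ and $\ddot h$ be the derivatives at $t=0$ of the support function of the body with $\psi=tv$. Then $\dot h=v\,e\cdot\xi$, and $\ddot h$ is a quadratic form in $(v,\nabla v)$. The second variation of the penalty is
\[
\Pi(v)=\int a\,\bigl(\pi''(h_L-h_*)\,\dot h^2+\pi'(h_L-h_*)\,\ddot h\bigr)\,d\sigma .
\]
Its coefficients vanish outside $\{H>0\}$. As $L$ is $a$-optimal, $\BB+\Pi\ge0$, and by density this holds on all of $W^{2,2}$.

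The function $v$ of the lemma has $\Pi(v)=0$, so it lies in the kernel of the non-negative form $\BB+\Pi$. Thus it is a weak solution of the linearized Euler equation of $E_a$. This equation is elliptic of fourth order with smooth coefficients, so $v$ is smooth. The corresponding variations $\dot h$ and $\dot w$ solve the linearization of \eqref{eq:EL} and vanish on an open set. Lemma~\ref{l:uc} gives $\dot h=0$, that is, $v=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:main}}

In this subsection the constants do not depend on $k$, and $o(\cdot)$ refers to $k\to\infty$.

Let $\psi_k$ describe $L_k$. On $\Gamma^\pm$ put $u_k=u+\psi_k$ and $H_k=-\LL[u_k]$. By \eqref{eq:force}, $0\le H_k\le Ck^m$. Since $\LL[u]=\theta\,\partial_i(U^{ij}Y_j)$ and $u_k\to u$ in $C^3$,
\begin{equation}\label{eq:Hk}
H_k-H\text{ is the divergence of a field that tends to $0$ uniformly.}
\end{equation}
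The supports of $H_k$ and $H$ lie in a fixed compact subset of the interior of $\Gamma^\pm$.

For each of the $N\le C\eps^{-m}$ caps that meet $Z_k$, let $x_j$ be the projection of the point of $\partial L_k$ with normal $\xi_j$. Let $B_j$ be the ball with centre $x_j$ and radius $r=C_1\eps/k$. The Gauss maps of the $L_k$ are uniformly bi-Lipschitz, and at a point of $\partial L_k\cap\partial K_k$ the normal belongs to $Z_k$. So, for a suitable $C_1$ and large $k$, the balls $3B_j$ are disjoint and lie in $\Gamma^\pm$, while the balls $\frac12B_j$ cover the support of $H_k$ and the contact set of $L_k$ with $\partial K_k$. Moreover,
\begin{equation}\label{eq:small}
Nr^m\to0,\qquad k^mr\to0 .
\end{equation}
Put $G=\partial L\setminus\bigcup B_j$ and $A_j=2B_j\setminus B_j$.

Keep $k$ fixed for a moment and let $K\to K_k$. By Lemma~\ref{l:Kk}, the maximizers in $K$ converge to $L_k$. Outside the balls $\frac12B_j$ the surface $\partial L_k$ is interior to $K_k$, so there these maximizers are locally maximal with force $0$. By Proposition~\ref{p:local}(ii) they converge to $L_k$ in $C^3$ outside the balls $\frac34B_j$.

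Suppose now that the proposition fails for infinitely many $k$. For each of them take a body $K$ with two different maximizers, described by $\psi^0$ and $\psi^1$. We take $K$ so close to $K_k$ that $\psi^0,\psi^1$ are within $\eta_k$ of $\psi_k$, uniformly everywhere and in $C^2$ outside the balls $\frac34B_j$. Here $\eta_k\le1/k$ depends only on $k$ and is specified in Step~2. Put
\[
v=\psi^1-\psi^0,\qquad \psi^t=\psi^0+tv,\qquad u^t=u+\psi^t,\qquad \omega=\|v\|_{W^{2,2}(G)} .
\]
Maximizers are maximal from inside, and ours converge to $L$ as $k\to\infty$. By Proposition~\ref{p:local}(i), the measures $\mu_{u^0}$ and $\mu_{u^1}$ have densities that are bounded on $\Gamma^\pm$, uniformly in $k$.

\medskip\noindent
\emph{Step 1: the midpoint.} For $0\le t\le1$ the surface $\psi^t$ is locally convex. Indeed, over $B_j$ it is the graph of a convex combination of convex functions, and outside the balls $\frac34B_j$ it is close to $\partial L$ in $C^2$. So it bounds a convex body. This body lies in $K$, because its boundary points lie on segments joining points of $K$. Hence its affine surface area is at most $A(K)$, the common value at $t=0$ and $t=1$.

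Take $t=\frac12$, and put $a_i=(\det D^2u^i)^\theta$. Taylor's formula on $G$ and \eqref{eq:concave} on the balls give
\begin{equation}\label{eq:mid}
\tfrac18\BB_G(v)+c\sum_j\int_{B_j}(a_1-a_0)^2\,dx\le o(1)\,\omega^2 .
\end{equation}
If $\omega=0$, then $u^0$ and $u^1$ have the same Monge--Amp\`ere measure in each $B_j$ and the same boundary values. They are then equal, which is excluded. So $\omega>0$.

Let $\Delta_j=J(u^1,B_j)-J(u^0,B_j)$. Since $|\BB_G(v)|\le C\omega^2$, inequality \eqref{eq:mid} yields $\sum\Delta_j^2\le Cr^m\omega^2$. Thus
\begin{equation}\label{eq:Delta}
\sum_j|\Delta_j|\le C(Nr^m)^{1/2}\omega=o(\omega).
\end{equation}

\medskip\noindent
\emph{Step 2: varying one ball at a time.} Let $\zeta_j$ be a smooth function with $0\le\zeta_j\le1$, equal to $1$ on $B_j$, compactly supported in $2B_j$, and with $|D^i\zeta_j|\le Cr^{-i}$ for $i=1,2$. For $i=0,1$ define
\[
I_j^i(y)=\theta\int_{A_j}(\det D^2u^i)^{\theta-1}\cof D^2u^i:D^2(\zeta_jy)\,dx .
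\]
Define $I_j(y)$ in the same way, with $u_k$ in place of $u^i$.

For small $t>0$, the functions $u^0+t\zeta_jv$ and $u^1-t\zeta_jv$ are convex and lie between $u^0$ and $u^1$. So they describe convex bodies in $K$. By concavity,
\[
J(u^t,B_j)-J(u^0,B_j)\ge t\Delta_j,\qquad J(u^{1-t},B_j)-J(u^1,B_j)\ge-t\Delta_j .
\]
On $A_j$ we may differentiate in $t$. The maximality of the two bodies therefore gives
\begin{equation}\label{eq:sandwich}
I_j^0(v)\le-\Delta_j\le I_j^1(v).
\end{equation}

Let $\ell_j$ be the affine function for which $v-\ell_j$ and its gradient have mean zero on $A_j$. This annulus is connected, since $m\ge2$. Poincar\'e's inequality gives
\[
|I^i_j(v-\ell_j)|\le C\int_{A_j}|D^2v|\,dx .
\]
Since $D^2(\zeta_j\ell_j)=0$ on $B_j$ and $u_k$ is smooth, two integrations by parts over $2B_j$ give
\[
I_j(\ell_j)=\int\zeta_j\ell_j\,\LL[u_k]\,dx=-\int_{B_j}\ell_jH_k\,dx .
\]
Finally, $\|\zeta_j\ell_j\|_{C^2}/\omega$ is bounded by a number that depends only on $k$. So $\eta_k$ can be fixed in advance in such a way that $\sum_j|I_j^i(\ell_j)-I_j(\ell_j)|\le\omega/k$ for $i=0,1$. Combining these facts with \eqref{eq:sandwich}, \eqref{eq:Delta} and \eqref{eq:small}, we obtain
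\begin{equation}\label{eq:pin}
\sum_j\Bigl|\int_{B_j}\ell_jH_k\,dx\Bigr|\le\sum_j|\Delta_j|+C(Nr^m)^{1/2}\omega+\frac{2\omega}k=o(\omega).
\end{equation}

\medskip\noindent
\emph{Step 3: the limit.} Define $\tilde v=\ell_j+(1-\zeta_j)(v-\ell_j)$ on $2B_j$, and $\tilde v=v$ elsewhere. Then $\tilde v=\ell_j$ on $B_j$, and Poincar\'e's inequality gives
\[
\|\tilde v\|_{W^{2,2}(\partial L)}\le C\omega,\qquad \|\tilde v-v\|_{W^{1,2}(G)}\le Cr\omega .
\]
Along a subsequence, $\tilde v/\omega$ converges to some $v_\infty$, weakly in $W^{2,2}$ and strongly in $W^{1,2}$. We check three properties of $v_\infty$.

First, $v_\infty\ne0$. Indeed, \eqref{eq:garding} and \eqref{eq:mid} imply $\|v\|_{W^{1,2}(G)}\ge c\,\omega$.

Second, $\BB(v_\infty)\le0$. Let $G'=\partial L\setminus\bigcup2B_j$. Since $\beta\ge0$ on the annuli,
\[
\BB_{G'}(\tilde v)=\BB_{G'}(v)\le\BB_G(v)\le o(1)\,\omega^2 .
\]
The complement of $G'$ has measure tending to $0$, so $\mathbf 1_{G'}\nabla^2\tilde v/\omega\to\nabla^2v_\infty$ weakly in $L^2$. The claim follows from weak lower semicontinuity, as $\beta$ is convex in the second derivatives.

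Third, $v_\infty=0$ on $\{H>0\}$. The oscillation of $\ell_j$ on $B_j$ is at most $2r|D\ell_j|$. So \eqref{eq:pin} and \eqref{eq:small} give
\[
\int|\tilde v|\,H_k\,dx\le\sum_j\Bigl|\int_{B_j}\ell_jH_k\,dx\Bigr|+Ck^mr\int|D\tilde v|\,dx=o(\omega).
\]
The functions $|\tilde v|/\omega$ are bounded in $W^{1,2}$ and converge to $|v_\infty|$ in $L^2$. By \eqref{eq:Hk}, $\int|v_\infty|H\,dx=0$.

These three properties contradict Lemma~\ref{l:stable}. This proves Proposition~\ref{p:main}, and with it Theorems~\ref{th:unique} and~\ref{th:shape}.\qed

\section{The remaining bodies}\label{sec:questions}

The proof uses the freedom to move the container. It does not show that a prescribed body, such as the cube, belongs to $\mathcal U$, and it produces no body outside $\mathcal U$.

\medskip\noindent
{\bf Question 1.} Does every convex body in $\RR^d$ contain exactly one maximizer?

\medskip
By Theorem~\ref{th:count}, a positive answer would remove the exceptional set from Theorem~\ref{th:shape}. The constant in Theorem~\ref{th:count} is defined by a limit, whereas in the plane it is known explicitly \cite{B97}.

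\medskip\noindent
{\bf Question 2.} What is the value of $c_d$ for $d\ge3$?

\appendix
\section{Local estimates and unique continuation}

The proof of Proposition~\ref{p:local} follows the method of Trudinger and Wang \cite[Sections 4--6]{TW}: approximation by smooth solutions, followed by a maximum principle for the determinant. We give the details, because we need a one-sided version and uniformity along sequences.

We use the following theorem of Le~\cite{Le}. Let $B$ be a ball, $\varphi$ a smooth function on $\overline B$, $\tau>0$ a constant, and $f\in L^p(B)$ with $p>m$. Then the problem
\[
\LL[v]=f\ \text{ in }B,\qquad v=\varphi,\quad(\det D^2v)^{\theta-1}=\tau\ \text{ on }\partial B
\]
has a unique uniformly convex solution in $W^{4,p}(B)$. Its norm and its uniform convexity are controlled by $\|f\|_p$ and the other data. By Schauder's fixed point theorem, the problem is also solvable with a bounded Lipschitz right-hand side $f(x,v)$, and the solution is then $C^4$ in $B$.

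\begin{lemma}\label{l:approx}
Let $B'$ be a smaller ball concentric with $B$. If $u$ is maximal with force $g$, it is the uniform limit of functions $v_k\in C^4(B)$ with $D^2v_k>0$ such that, on $B'$, $|\LL[v_k]|\le\|g\|_\infty+1$ and $\LL[v_k]\to g$ almost everywhere. If $u$ is maximal from inside, it is the uniform limit of such functions with $\LL[v_k]\le1$ on $B'$.
\end{lemma}

\begin{proof}
Write $J(\cdot)$ for $J(\cdot,B)$. Let $\varphi_k$ and $g_k$ be mollifications of $u$ and $g$, with $g=0$ in the second case. Fatou's lemma gives $\liminf J(\varphi_k)\ge J(u)$. Let $T$ be truncation to $[-1,1]$. Put $\iota=0$ in the first case and $\iota=1$ in the second. With $z=v_k-\varphi_k$ and $z_-=\max(-z,0)$, solve
\[
\LL[v_k]=g_k+(1+k\dist(x,B'))\,T(z)-\iota kT(z_-)
\]
with boundary data $\varphi_k$ and $\tau_k$. Concavity and integration by parts give
\[
J(\varphi_k)\le J(v_k)-\int_B\LL[v_k]\,z-\theta\tau_k\int_{\partial B}V^{\nu\nu}z_\nu ,
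\]
where $\nu$ is the outer normal and $V^{\nu\nu}$ is the determinant of the tangential part of $D^2v_k$. This tangential part is positive, and it equals that of $D^2\varphi_k$ plus $z_\nu I$ divided by the radius of $B$. So, where $z_\nu<0$, both $|z_\nu|$ and $V^{\nu\nu}$ are bounded in terms of $\varphi_k$ alone. Choosing $\tau_k$ small, we obtain
\begin{multline}\label{eq:energy}
J(\varphi_k)+\int g_kz+\int(1+k\dist(x,B'))\,T(z)z+\iota k\int T(z_-)z_-\\
\le J(v_k)+\frac1k .
\end{multline}

The right-hand side is at most $C(1+\|z\|_\infty)^\kappa$. As $v_k$ is convex with bounded boundary values, $\|z\|_\infty\le C+C\int_AT(z)z$ for a fixed closed annulus $A\subset B\setminus\overline{B'}$. Hence \eqref{eq:energy} bounds $\|z\|_\infty$ for large $k$.

A subsequence of $v_k$ therefore converges locally uniformly to a convex function $v$. By \eqref{eq:energy}, $v=u$ outside $B'$, and $v\ge u$ if $\iota=1$. By convexity and the boundary condition, the convergence is uniform on $\overline B$. The upper semicontinuity of $\Omega$, applied to the bodies $\{v_k(x)\le t\le C\}$, gives $\limsup J(v_k)\le J(v)$. So
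\[
J(u)+\int g\,(v-u)+\int T(v-u)(v-u)\le J(v).
\]
Since $v$ is an allowed competitor, $v=u$. The statements on $\LL[v_k]$ can now be read off the equation.
\end{proof}

\begin{lemma}\label{l:det}
Let $v$ be $C^4$ with $D^2v>0$ near the compact set $\{v\le0\}$, and let $|v|+|Dv|\le C_0$ on this set. Put $\rho=\log\det D^2v$ and $(v^{ij})=(D^2v)^{-1}$. Suppose that
\begin{equation}\label{eq:rho}
v^{ij}\rho_{ij}\ge\theta\,v^{ij}\rho_i\rho_j-C_0e^{\theta\rho}\quad\text{wherever }\rho\ge0 .
\end{equation}
Then $|v|^{d+1}\det D^2v\le C(d,C_0)$ on $\{v<0\}$.
\end{lemma}

\begin{proof}
Let $\gamma=d+1=1/\theta$ and $\alpha=1/(4C_0^2)$. Consider a maximum point of $\rho+\gamma\log(-v)+\alpha|Dv|^2$. We may assume that $\rho\ge0$ there. At this point $\rho_i=-\gamma v_i/v-2\alpha v_lv_{li}$, and
\[
0\ge v^{ij}\rho_{ij}+\frac{\gamma m}v-\gamma\frac{v^{ij}v_iv_j}{v^2}+2\alpha\Delta v+2\alpha v_l\rho_l .
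\]
Insert \eqref{eq:rho} and the formula for $\rho_i$. The terms in $v^{ij}v_iv_j/v^2$ cancel, since $\theta\gamma=1$. As $e^{\theta\rho}\le(\Delta v)^\kappa$, we get
\[
0\ge2\alpha\Delta v-4\alpha^2v_{ij}v_iv_j-\frac C{|v|}-C_0(\Delta v)^\kappa
\ge\alpha\Delta v-\frac C{|v|}-C_0(\Delta v)^\kappa .
\]
Since $\kappa<1$, this bounds $|v|\Delta v$ at the maximum point. Since $\gamma\ge m$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:local}]
Let $v$ be one of the approximations of $u_j$ given by Lemma~\ref{l:approx}. When $j$ is large and the approximation is good, $v$ is uniformly close to $u$. Put $f=\LL[v]/(\theta(1-\theta))$. Let $v^*$ be the Legendre transform of $v$, and $\rho^*=\log\det D^2v^*$. A direct computation gives
\[
v^{ij}\rho_{ij}=(1-\theta)v^{ij}\rho_i\rho_j-fe^{-\theta\rho},\qquad
v^{*ij}\rho^*_{ij}=\theta\,v^{*ij}\rho^*_i\rho^*_j+fe^{\theta\rho^*}.
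\]
So $v$ satisfies \eqref{eq:rho} if $f$ is bounded above, and $v^*$ does if $f$ is bounded below.

In case (i), choose $B'$ to contain the compact set $\{u\le\ell\}$, and apply Lemma~\ref{l:det} to $v-\ell$. This bounds $\det D^2v$ near $x_0$. The bound passes to $\mu_{u_j}$ by the weak continuity of Monge--Amp\`ere measures.

In case (ii), $u$ is strictly convex near $x_0$ and $u^*$ is strictly convex near $Du(x_0)$. So both functions have small compact sections about these points. Lemma~\ref{l:det}, applied to $v$ and to $v^*$ after subtracting affine functions, gives $c\le\det D^2v\le C$ on a fixed neighbourhood of $x_0$. This neighbourhood contains a compact section of $v$ of fixed height.

The standard interior theory now applies. The H\"older estimate of Caffarelli and Guti\'errez for the linearized Monge--Amp\`ere equation \cite{CG}, in the form with bounded right-hand side \cite{TW08}, bounds $(\det D^2v)^{\theta-1}$ in $C^\alpha$. Caffarelli's estimate \cite{Ca2} then bounds $v$ in $C^{2,\alpha}$, so $D^2v\ge cI$. Linear elliptic estimates bound $\det D^2v$ in $W^{2,p}$, and $v$ in $W^{4,p}$. These bounds and the equation pass to $u_j$.
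\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:uc}]
Suppose that the support of $(y,z)$ is neither empty nor the whole sphere. Touching it from outside by a small ball, we find a point $p$ of the support and a smooth function $\psi$ near $p$ such that $\psi(p)=0$, $\nabla\psi\ne0$, and $\psi<0$ on the rest of the support. Put $\varphi=e^{\mu\psi}$ with $\mu$ large, and $\|f\|=\|e^{\tau\varphi}f\|_{L^2}$. H\"ormander's Carleman estimate \cite[Chapter~8]{Ho} states that
\[
\tau^{3/2}\|f\|+\tau^{1/2}\|\nabla f\|+\tau^{-1/2}\|\nabla^2f\|\le C\|P_if\|
\]
for large $\tau$ and all smooth $f$ supported near $p$.

Let $\zeta$ be a cutoff function equal to $1$ near $p$. Add $\tau$ times the estimate for $P_1(\zeta y)$ to the estimate for $P_2(\zeta z)$. The left-hand side then controls
\[
\tau^{5/2}\|\zeta y\|+\tau^{3/2}\|\nabla(\zeta y)\|+\tau^{1/2}\|\nabla^2(\zeta y)\|+\tau^{3/2}\|\zeta z\|+\tau^{1/2}\|\nabla(\zeta z)\| .
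\]
For large $\tau$ this absorbs all terms on the right except those containing derivatives of $\zeta$. The latter are supported where $\varphi\le1-c$, so they are $O(\tau e^{\tau(1-c)})$. Letting $\tau\to\infty$ shows that $y=z=0$ near $p$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B95} I. \Barany, \emph{The limit shape of convex lattice polygons}, Discrete Comput. Geom. \textbf{13} (1995).

\bibitem{B97} I. \Barany, \emph{Affine perimeter and limit shape}, J. Reine Angew. Math. \textbf{484} (1997), 71--84.

\bibitem{B02} I. \Barany, \emph{Random points, convex bodies, lattices}, Proceedings of the ICM (Beijing, 2002), arXiv:math/0304462.

\bibitem{BBL} I. \Barany, J. Bureaux and B. Lund, \emph{Convex cones, integral zonotopes, limit shape}, arXiv:1610.06400.

\bibitem{BL} I. \Barany{} and D. G. Larman, \emph{The convex hull of the integer points in a large ball}, Math. Ann. \textbf{312} (1998), 167--181.

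\bibitem{BV} I. \Barany{} and A. M. Vershik, \emph{On the number of convex lattice polytopes}, Geom. Funct. Anal. \textbf{2} (1992), 381--393.

\bibitem{Ca1} L. A. Caffarelli, \emph{A localization property of viscosity solutions to the Monge--Amp\`ere equation and their strict convexity}, Ann. of Math. \textbf{131} (1990), 129--134.

\bibitem{Ca2} L. A. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}, Ann. of Math. \textbf{131} (1990), 135--150.

\bibitem{Ca3} L. A. Caffarelli, \emph{Some regularity properties of solutions of Monge Amp\`ere equation}, Comm. Pure Appl. Math. \textbf{44} (1991), 965--969.

\bibitem{CG} L. A. Caffarelli and C. E. Guti\'errez, \emph{Properties of the solutions of the linearized Monge--Amp\`ere equation}, Amer. J. Math. \textbf{119} (1997), 423--465.

\bibitem{CM} D. Cioranescu and F. Murat, \emph{A strange term coming from nowhere}, Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, 1997, 45--93.

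\bibitem{Ho} L. H\"ormander, \emph{Linear Partial Differential Operators}, Springer, 1963.

\bibitem{Hug} D. Hug, \emph{Contributions to affine surface area}, Manuscripta Math. \textbf{91} (1996), 283--301.

\bibitem{KM} D. Y. Kleinbock and G. A. Margulis, \emph{On effective equidistribution of expanding translates of certain orbits in the space of lattices}, arXiv:math/0702433.

\bibitem{Le} N. Q. Le, \emph{$W^{4,p}$ solution to the second boundary value problem of the prescribed affine mean curvature and Abreu's equations}, J. Differential Equations (2016), arXiv:1506.06727.

\bibitem{Lut} E. Lutwak, \emph{Extended affine surface area}, Adv. Math. \textbf{85} (1991), 39--68.

\bibitem{Sch} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Sch14} R. Schneider, \emph{Affine surface area and convex bodies of elliptic type}, Period. Math. Hungar. \textbf{69} (2014), 120--125.

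\bibitem{STW} W. Sheng, N. S. Trudinger and X.-J. Wang, \emph{Enclosed convex hypersurfaces with maximal affine area}, Math. Z. \textbf{252} (2006), 497--510.

\bibitem{Si} Ya. G. Sinai, \emph{A probabilistic approach to the analysis of the statistics of convex polygonal lines}, Funktsional. Anal. i Prilozhen. \textbf{28} (1994), 41--48.

\bibitem{TW} N. S. Trudinger and X.-J. Wang, \emph{The affine Plateau problem}, J. Amer. Math. Soc. \textbf{18} (2005), 253--289.

\bibitem{TW08} N. S. Trudinger and X.-J. Wang, \emph{The Monge--Amp\`ere equation and its geometric applications}, Handbook of Geometric Analysis, Vol.~I, International Press, 2008, 467--524.

\bibitem{V} A. M. Vershik, \emph{The limit form of convex integral polygons and related problems}, Funktsional. Anal. i Prilozhen. \textbf{28} (1994), 16--25.

\bibitem{VZ} A. M. Vershik and O. Zeitouni, \emph{Large deviations in the geometry of convex lattice polygons}, Israel J. Math. \textbf{109} (1999), 13--28.

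\end{thebibliography}

\end{document}
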